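\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{The endpoints of Teichm\"uller rays on the Bers boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that every Teichm\"uller ray converges in every Bers compactification of a finite-dimensional Teichm\"uller space. The ending laminations of the endpoint are the minimal components of the vertical foliation, and its new conformal boundary is the limit surface of the ray. Consequently, whether two rays have the same endpoint does not depend on the base point of the Bers slice. Every point of the Bers boundary is such an endpoint. For a convex cocompact Kleinian group with incompressible boundary, we show that a Teichm\"uller ray of deformations either converges or leaves every compact set. Furthermore, every Teichm\"uller disk has a non-tangential limit at every point of its boundary circle, and almost every Teichm\"uller disk extends to an embedded closed disk in the Bers compactification.
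\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $3g-3+n\geq1$, and let $\T(S)$ be its Teichm\"uller space. For $Z,X\in\T(S)$, let $Q(Z,X)$ be the quasi-Fuchsian representation uniformizing $X$ and the mirror image $\bar Z$ of $Z$. The Bers slice $B_Z=\{Q(Z,X)\mid X\in\T(S)\}$ realizes $\T(S)$ as a bounded complex domain. In 1970, Bers \cite{Ber} began the study of its boundary $\partial B_Z$, whose points are Kleinian groups. By Fatou's theorem, almost every ray in a given Teichm\"uller disk has an endpoint on $\partial B_Z$.

Two classes of individual rays are understood. In 1975, Masur \cite{Mas75} showed that a Jenkins--Strebel ray tends to a noded surface (see also \cite{HS}). By the work of Abikoff \cite{Abi} in 1977, such a ray ends at a geometrically finite point of $\partial B_Z$. In 2001, Brock \cite{Bro01} used the length function to show that a lamination whose length tends to zero cannot be realized in any limit group. Together with the ending lamination theorem of Minsky \cite{Min10} and Brock, Canary and Minsky \cite{BCM}, this gives an endpoint when the vertical foliation leaves nothing but pairs of pants in its complement. The minimal filling case plays a basic role in Miyachi's function theory on $\T(S)$ \cite{Miy}.

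For the remaining rays, a limit group has degenerate ends and also geometrically finite ends with moduli. The foliation does not determine these moduli, which are the data forgotten in Ohshika's reduced Bers boundary \cite{Ohs}. They are delicate: in 1990, Kerckhoff and Thurston \cite{KT} found that limits of one sequence in $\T(S)$ can have different moduli in different slices. Other boundaries give no clear indication. In 2008, Lenzhen \cite{Len} constructed a ray with no limit on the Thurston boundary, while Walsh \cite{Wal} proved that all rays converge on the Gardiner--Masur boundary. We have not found the general case of the following problem settled in the literature.

\medskip
\noindent{\bf Problem:} {\em Does every Teichm\"uller ray have an endpoint on the Bers boundary? If so, which Kleinian group is it?}
\medskip

We answer both questions. The idea is taken from Hu, Lyu, Miyachi and Qi \cite{HLMQ}. They studied the \emph{limit surface} of a ray, Gupta's conformal limit \cite{Gup}, which is built by attaching half planes and half-infinite cylinders to the critical graph. Under a unique ergodicity assumption, they showed that it holds exactly the information about the limiting distance of two rays that the weighted foliations miss. They extracted this information by a normal family argument on an exhaustion of the limit surface. We apply that argument to maps into the domain of discontinuity.

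To state the results we need some notation. Let $X_t$ be the ray from $X$ determined by a quadratic differential $q$. Its vertical foliation $V(q)$, viewed as a measured lamination, consists of closed leaves and of minimal components $\lambda_1,\dots,\lambda_r$ that are not closed. Let $U_j$ be the subsurface filled by $\lambda_j$. The closed leaves and the non-peripheral boundary curves of the $U_j$ form a multicurve $C_q$. Besides the $U_j$, the surface $S\setminus C_q$ has components $W_1,\dots,W_m$. The components of the limit surface with negative Euler characteristic are marked Riemann surfaces $X_{\infty,i}\in\T(W_i)$ (see \S\ref{sec:limit}).

\begin{theorem}\label{thm:main}
For every Teichm\"uller ray $X_t$ and every $Z\in\T(S)$, the representations $Q(Z,X_t)$ converge to a point $\rho_q\in\partial B_Z$ as $t\to\infty$.
\begin{itemize}
\item[(i)] The accidental parabolic curves of $\rho_q$ are the curves of $C_q$. Its ending laminations are $\lambda_1,\dots,\lambda_r$, and its marked conformal boundary consists of $\bar Z$ and $X_{\infty,1},\dots,X_{\infty,m}$.
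\item[(ii)] The convergence is strong, and the limit sets converge in the Hausdorff topology.
\end{itemize}
\end{theorem}

No assumption is made on the transverse measures. The theorem gives a counterpart of the criterion for asymptotic rays in \cite{HLMQ}, in which the weights no longer appear.

\begin{corollary}\label{cor:same}
Two Teichm\"uller rays have the same endpoint on $\partial B_Z$ if and only if they have the same multicurve $C_q$, the same laminations $\lambda_j$ and the same marked surfaces $X_{\infty,i}$. This condition is independent of $Z$.
\end{corollary}

\begin{corollary}\label{cor:onto}
Every point of $\partial B_Z$ is the endpoint of a Teichm\"uller ray.
\end{corollary}

Thus the change of base point $B_Z\to B_{Z'}$, which by \cite{KT} need not extend continuously, extends to a bijection of the closures that is continuous along every Teichm\"uller ray.

The method also applies to other Kleinian groups. We call a torsion-free geometrically finite group $G$ \emph{admissible} if its domain of discontinuity $\Omega(G)$ is non-empty and each component is a Jordan domain with quasi-Fuchsian stabilizer. Quasi-Fuchsian groups are admissible, and so are the groups of convex cocompact manifolds with non-empty incompressible boundary. A non-zero integrable holomorphic quadratic differential on $\Omega(G)/G$, which may vanish on some components, defines a ray $\rho_t$ in the space $AH(G)$ of discrete faithful representations.

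\begin{theorem}\label{thm:general}
If $G$ is admissible, then every Teichm\"uller ray $\rho_t$ either converges in $AH(G)$ or eventually leaves every compact subset of $AH(G)$.
\end{theorem}

So a convergent subsequence, such as the one provided by Thurston's double limit theorem \cite{Thu2}, forces the whole ray to converge. For acylindrical manifolds $AH(G)$ is compact \cite{Thu1}, and all rays converge. The statement is false for Schottky groups (see the remark in \S\ref{sec:degenerate}).

Finally we consider the Teichm\"uller disk $\tau_q\colon\D\to\T(S)$ of $q$. In 1999, Minsky \cite{Min99} proved that the Bers slice of the punctured torus is a Jordan domain. Part (iii) below extends this to disks in all dimensions. We call $q$ \emph{rigid} if every $W_i$ is a pair of pants.

\begin{theorem}\label{thm:disk}
Let $\Phi(z)=Q(Z,\tau_q(z))$ for $z\in\D$.
\begin{itemize}
\item[(i)] $\Phi$ has a non-tangential limit at every point of $\partial\D$, and the limits at distinct points are distinct.
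\item[(ii)] $\Phi$ has an unrestricted limit at $e^{i\theta}$ whenever $e^{-i\theta}q$ is rigid. This holds for all but countably many $\theta$.
\item[(iii)] For Masur--Veech almost every $q$ and for every $Z$, the map $\Phi$ extends to a topological embedding $\overline{\D}\to\overline{B_Z}$.
\end{itemize}
\end{theorem}

We do not decide which alternative of Theorem \ref{thm:general} holds in general, nor when $\Phi$ has an unrestricted limit in a non-rigid direction.

Section 2 fixes notation and states the results on Kleinian groups that we quote. Section 3 constructs the limit surface. Section 4 shows that it appears in the conformal boundary of every limit group. Section 5 treats the degenerate ends and proves Theorem \ref{thm:main}, its corollaries and Theorem \ref{thm:general}. Section 6 proves Theorem \ref{thm:disk}.

\section{Preliminaries}

\subsection{Teichm\"uller rays}

Let $q$ be a holomorphic quadratic differential of norm one on $X\in\T(S)$, with at most simple poles at the punctures. In natural coordinates $x+iy$ of $q$, the surface $X_t$ is obtained by the stretch
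$$
x+iy\mapsto e^{2t}x+iy,
$$
whose Beltrami coefficient is $(\tanh t)\,\bar q/|q|$. We give $X_t$ the resulting flat metric, so that vertical lengths do not depend on $t$. The Teichm\"uller disk $\tau_q(z)$ is defined by the Beltrami coefficient $z\bar q/|q|$. Its radius towards $e^{i\theta}$ is the ray of $e^{-i\theta}q$.

\subsection{Measured foliations}

The vertical and horizontal foliations $V(q)$ and $H(q)$ have transverse measures $|dx|$ and $|dy|$. We identify measured foliations with elements of the space $\ML(S)$ of measured laminations \cite{Lev}. Every non-zero element is the vertical foliation of some differential \cite{HM}. Write $\ell_Y$ for hyperbolic length and $\Ext_Y$ for extremal length on $Y$. Since $\ell_Y^2\leq2\pi|\chi(S)|\Ext_Y$ and $\Ext_{X_t}(V(q))=e^{-2t}$, we have
\begin{equation}\label{eq:length}
\ell_{X_t}(V(q))\leq\sqrt{2\pi|\chi(S)|}\;e^{-t}.
\end{equation}

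\subsection{Kleinian groups}\label{sec:kleinian}

Let $G$ be a finitely generated, torsion-free, non-abelian Kleinian group. The space $AH(G)$ consists of the conjugacy classes of discrete faithful representations $G\to\mathrm{PSL}_2(\mathbb C)$ that send parabolic elements to parabolic elements. With the topology of algebraic convergence it is locally compact and metrizable. We write $\Omega(\rho)$ and $\Lambda(\rho)$ for the domain of discontinuity and the limit set of $\rho(G)$, and $N_\rho=\mathbb H^3/\rho(G)$. Algebraic convergence $\rho_k\to\rho$ is \emph{strong} if every accumulation point of a sequence $\rho_k(\gamma_k)$, $\gamma_k\in G$, lies in $\rho(G)$.

By an \emph{end} of $N_\rho$ we mean an end of the complement of standard cusp neighborhoods. By tameness \cite{Bon,Can93,Ago,CG}, there are finitely many ends, each of the form $F\times[0,\infty)$ with $\chi(F)<0$. The surfaces $F$, together with annuli and tori, make up the boundary of a compact core. Hence
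\begin{equation}\label{eq:euler}
\sum_{\text{ends}}\chi(F)=2\chi(G).
\end{equation}
An end is either geometrically finite or degenerate. The geometrically finite ends correspond to the components of the conformal boundary $\Omega(\rho)/\rho(G)$. These components have finite type by Ahlfors' finiteness theorem, and they are the invariants of the corresponding ends. The invariant of a degenerate end is its ending lamination, which is minimal and fills $F$.

\begin{theorem}[\cite{Min10,BCM}]\label{thm:ELT}
A hyperbolic $3$-manifold with finitely generated fundamental group and incompressible ends is determined up to isometry by its topological type, including its cusps, and its end invariants.
\end{theorem}

\begin{theorem}[\cite{Thu0,Can96}]\label{thm:cover}
Let $\widehat N\to N$ be a covering of hyperbolic $3$-manifolds of infinite volume with finitely generated fundamental groups. Every degenerate end of $\widehat N$ has a neighborhood that finitely covers a neighborhood of a degenerate end of $N$.
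\end{theorem}

\subsection{Surface groups and Bers slices}\label{sec:bers}

For the group of a finite-area hyperbolic structure on $S$ we write $AH(S)$. The closure $\overline{B_Z}$ in $AH(S)$ is compact. It is naturally homeomorphic to the closure of the Bers embedding, a bounded holomorphic embedding of $\T(S)$ in the space of quadratic differentials on $\bar Z$ \cite{Ber}.

For $\rho\in\overline{B_Z}$, one end of $N_\rho$ has invariant $\bar Z$. The accidental parabolic curves form a multicurve $P(\rho)$, and the other ends correspond to the components $F$ of $S\setminus P(\rho)$. Each of these carries either a point of $\T(F)$ or an ending lamination filling $F$. By Theorem \ref{thm:ELT}, these marked data determine $\rho$.

The next statement combines Brock's continuity theorem with the description of unrealizable laminations by Thurston and Bonahon.

\begin{theorem}[\cite{Bro00,Thu0,Bon}]\label{thm:length}
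There is a continuous function $L$ on $AH(S)\times\ML(S)$ whose value on a weighted simple closed curve is the weight times the translation length. If $L(\rho,\mu)=0$, then every closed leaf of $\mu$ is parabolic for $\rho$, and every other component of $\mu$ is the ending lamination of an end of $N_\rho$.
\end{theorem}

Bers' inequality \cite{Ber} extends by continuity from curves to laminations:
\begin{equation}\label{eq:bers}
L(Q(Y,X),\mu)\leq2\,\ell_X(\mu).
\end{equation}

The last quoted result is needed only for Theorem \ref{thm:general}. Let $U\subseteq S$ be an essential subsurface other than an annulus or a pair of pants. Up to bounded error, the projection $\pi_U(X)$ of $X\in\T(S)$ to the curve complex of $U$ is the projection of a pants decomposition of bounded length. By Klarreich \cite{Kla}, the boundary of this complex is the space of minimal laminations filling $U$. A sequence of curves converges to such a lamination $\lambda$ if all its projective accumulation points are supported on $\lambda$.

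\begin{theorem}[{\cite[Theorem 1.1]{BBCM}}]\label{thm:BBCM}
If $Q(Y_k,X_k)$ converges in $AH(S)$, then $\pi_U(X_k)$ and $\pi_U(Y_k)$ do not converge to the same boundary point of the curve complex of $U$.
\end{theorem}

\section{The limit surface of a Teichm\"uller ray}\label{sec:limit}

The construction in this section is that of \cite{Gup} and \cite[\S3]{HLMQ}. We include proofs of the properties that we use.

\subsection{The decomposition of the surface}

Let $\Gamma_q$ be the finite critical graph of $q$ in the compactification of $X$. Its vertices are the zeros and the punctures, and its edges are the vertical saddle connections. The components of its complement are cylinders of closed leaves and minimal domains \cite[\S11]{Str}. Straightening the leaves turns these into the closed leaves and the components $\lambda_j$ of the lamination $V(q)$ \cite{Lev}. Take a small regular neighborhood of $\Gamma_q$, remove the punctures, and call its components the \emph{critical neighborhoods}.

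\begin{lemma}\label{lem:pieces}
Up to isotopy, the critical neighborhoods of negative Euler characteristic are exactly $W_1,\dots,W_m$.
\end{lemma}

\begin{proof}
Each cylinder and each minimal domain contains an essential non-peripheral curve. So a boundary curve of a critical neighborhood $A$ cannot bound a disk or a once-punctured disk on the side away from $A$. It follows that either $A$ is itself a disk or a once-punctured disk, or all its boundary curves are essential and non-peripheral.

In the first case $A$ is adjacent to a minimal domain. Adding these disks to the minimal domains gives the subsurfaces $U_j$. The complement of the $U_j$ and of the critical neighborhoods with $\chi<0$ is a union of annuli. Each such annulus contains a cylinder or is adjacent to some $U_j$, and the core curves of these annuli are the curves of $C_q$.
\end{proof}

\subsection{The half-plane surfaces}

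Attach to $\Gamma_q$ the infinite vertical rays that start at its vertices. A \emph{side} of the resulting graph is a maximal edge path that makes an angle $\pi$ on its right at each vertex. There are finitely many sides, and together they traverse each edge once in each direction. A side is either a circle, or a line made of two rays and finitely many saddle connections.

Glue the Euclidean product $\sigma\times[0,\infty)$ to each side $\sigma$, and remove the punctures. This gives a flat surface with one component for each component of $\Gamma_q$. Let $X_{\infty,i}$ be the component that corresponds to $W_i$ by Lemma \ref{lem:pieces}, and put $X_\infty=\bigsqcup_{i=1}^mX_{\infty,i}$. The other components will not be used.

\begin{lemma}\label{lem:exhaust}
Each $X_{\infty,i}$ is a Riemann surface of finite type, marked by $W_i$. There are open sets $K_t\subset X_\infty$ and conformal embeddings $e_t\colon K_t\to X_t$ with the following properties.
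\begin{itemize}
\item[(1)] Each compact subset of $X_\infty$ lies in $K_t$ for all large $t$.
\item[(2)] The inclusion $K_t\cap X_{\infty,i}\to X_{\infty,i}$ is a homotopy equivalence. Under this identification, $e_t$ is homotopic to the restriction to $W_i$ of the marking of $X_t$.
\end{itemize}
\end{lemma}

\begin{proof}
For $R>0$, let $\sigma_R$ be the part of a side $\sigma$ that remains after each infinite ray is cut off at length $R$. Let $K(R,w)\subset X_\infty$ be the union of the sets $\sigma_R\times[0,w)$. These open sets exhaust $X_\infty$, and their inclusions are homotopy equivalences.

The union of $\Gamma_q$ and the closed initial segments of length $R$ of the rays is a compact embedded vertical graph containing all singularities. Hence there is $w(R)>0$ such that every non-trivial horizontal segment with both endpoints on this graph is longer than $2w(R)$. Following horizontal leaves away from the graph therefore embeds $K(R,w(R))$ isometrically in $X$. The image is isotopic to the union of the $W_i$, and this defines the marking.

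After the stretch we obtain an isometric embedding of $K(R,e^{2t}w(R))$ in $X_t$. Choose $R(t)\to\infty$ so slowly that $e^{2t}w(R(t))\to\infty$, and put $K_t=K(R(t),e^{2t}w(R(t)))$. Then (1) and (2) hold.

Consider an end of $X_{\infty,i}$ other than a puncture of $X$. It contains one annular component of $K(2R,2R)\setminus\overline{K(R,R)}$. The two boundary curves of this annulus are at distance at least $R$, and its area is $O(R^2)$. Its modulus is therefore bounded below for $R\geq1$. Taking $R=1,2,4,\dots$ shows that the end has infinite modulus, so it is conformally a punctured disk.
\end{proof}

\section{Geometrically finite ends of the limit groups}\label{sec:finite}

Let $G$ be admissible, let $X=\Omega(G)/G$, and let $q\neq0$ be an integrable holomorphic quadratic differential on $X$. Stretch the components on which $q$ does not vanish identically, and leave the others unchanged. Lifting this deformation gives quasiconformal maps $w_t$ of the sphere and representations $\rho_t(\gamma)=w_t\gamma w_t^{-1}$ with $\Omega(\rho_t)/\rho_t(G)=X_t$.

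We apply \S\ref{sec:limit} to each stretched component. An unchanged component is counted as one of the $W_i$, with $X_{\infty,i}$ equal to that component and $e_t$ the identity on it. Then Lemma \ref{lem:exhaust} holds for $X$, and the pieces $U_j$ and $W_i$ satisfy
\begin{equation}\label{eq:pieces}
\sum_j\chi(U_j)+\sum_i\chi(W_i)=\chi(X)=2\chi(G).
\end{equation}
A ray in a Bers slice is the case where $G$ is quasi-Fuchsian and $q$ vanishes on $\bar Z$.

Let $\rho$ be an accumulation point of the ray. Choose $t_k\to\infty$ and conjugate so that $\rho_k=\rho_{t_k}$ converges to $\rho$ as a homomorphism. For each $i$, fix a component of the preimage of $W_i$ in $\Omega(G)$, and let $G_i\cong\pi_1(W_i)$ be its stabilizer. The marking lets us write $X_{\infty,i}=\D/G_i$.

The next lemma plays the role of the normal family argument in \cite[\S5]{HLMQ}. For noded limit surfaces, arguments of this kind go back to Abikoff \cite{Abi}.

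\begin{lemma}\label{lem:embed}
There are injective holomorphic maps $h_i\colon\D\to\Omega(\rho)$, satisfying $h_i\circ\gamma=\rho(\gamma)\circ h_i$ for $\gamma\in G_i$, such that $h_i(\D)$ is a component of $\Omega(\rho)$ with stabilizer $\rho(G_i)$. They induce conformal isomorphisms from the $X_{\infty,i}$ onto distinct components of $\Omega(\rho)/\rho(G)$.
\end{lemma}

\begin{proof}
Let $D_{i,k}\subset\D$ be the preimage of $K_{t_k}\cap X_{\infty,i}$. By Lemma \ref{lem:exhaust}, these domains are simply connected and eventually contain each compact subset of $\D$. The map $e_{t_k}$ lifts to holomorphic maps
$$
h_{i,k}\colon D_{i,k}\to\Omega(\rho_k),\qquad h_{i,k}\circ\gamma=\rho_k(\gamma)\circ h_{i,k}\quad(\gamma\in G_i).
$$
For every $\gamma\in G$ we have
\begin{equation}\label{eq:precise}
\rho_k(\gamma)h_{i,k}(z)=h_{j,k}(z')\quad\Longrightarrow\quad i=j,\quad\gamma\in G_i,\quad z'=\gamma z.
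\end{equation}
Indeed, $e_{t_k}$ is injective, so $i=j$ and $z'=\eta z$ for some $\eta\in G_i$. Then $\rho_k(\eta^{-1}\gamma)$ fixes a point of $\Omega(\rho_k)$, and so $\gamma=\eta$. In particular, each $h_{i,k}$ is injective.

Choose three loxodromic elements of $\rho(G)$ with distinct attracting fixed points. The attracting fixed points of the corresponding elements of $\rho_k(G)$ converge to these points and are omitted by $h_{i,k}$. By Montel's theorem we may pass to a subsequence along which $h_{i,k}\to h_i$ locally uniformly on $\D$ for all $i$. The limit is equivariant. It is not constant, because the discrete torsion-free non-abelian group $\rho(G_i)$ fixes no point of the sphere. By Hurwitz's theorem, $h_i$ is injective and
\begin{equation}\label{eq:hurwitz}
y_k\to h_i(z)\quad\Longrightarrow\quad y_k=h_{i,k}(z_k)\text{ for large }k,\text{ with }z_k\to z.
\end{equation}

Suppose that the open set $h_i(\D)$ meets $\Lambda(\rho)$. Then it contains the attracting fixed point of a loxodromic element $\rho(\gamma)$. By \eqref{eq:hurwitz}, the attracting fixed point of $\rho_k(\gamma)$ lies in $\Omega(\rho_k)$ for large $k$, which is impossible. Hence $h_i(\D)\subset\Omega(\rho)$.

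Next suppose that $\rho(\gamma)h_i(z)=h_j(z')$. Apply \eqref{eq:hurwitz} to $y_k=\rho_k(\gamma)h_{i,k}(z)$, and then apply \eqref{eq:precise}. This gives $i=j$, $\gamma\in G_i$ and $z'=\gamma z$. Therefore the $h_i$ induce an injective holomorphic map
$$
\iota\colon X_\infty\to\Omega(\rho)/\rho(G).
$$

Let $R$ be the component containing $\iota(X_{\infty,i})$. Both $X_{\infty,i}$ and $R$ have finite type, so $\iota$ extends to a conformal isomorphism of their compactifications. If a puncture of $X_{\infty,i}$ were sent to a point of $R$, a small loop around it would lift to a closed loop in $\Omega(\rho)$. The non-trivial element of $G_i$ represented by this loop would then lie in the kernel of $\rho$. Hence $\iota(X_{\infty,i})=R$.

The translates of $h_i(\D)$ are thus pairwise disjoint or equal, and they cover the preimage of $R$. So $h_i(\D)$ is a component of $\Omega(\rho)$, and its stabilizer is $\rho(G_i)$.
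\end{proof}

The following is a form of a criterion of J\o rgensen and Marden \cite{JM}.

\begin{lemma}\label{lem:strong}
Suppose that $X_\infty\neq\emptyset$ and that $\iota$ is onto. Then, along the subsequence chosen above, $\Lambda(\rho_k)\to\Lambda(\rho)$ in the Hausdorff topology and $\rho_k\to\rho$ strongly.
\end{lemma}

\begin{proof}
Loxodromic fixed points are dense in $\Lambda(\rho)$, so each point of $\Lambda(\rho)$ is a limit of points of $\Lambda(\rho_k)$. Each point of $\Omega(\rho)$ has the form $\rho(\gamma)h_i(z)$, so by \eqref{eq:hurwitz} it is not an accumulation point of the sets $\Lambda(\rho_k)$. This proves the first assertion.

Suppose that $\rho_k(\gamma_k)\to\phi$ along a further subsequence. Then $\phi$ preserves $\Lambda(\rho)$, so $\phi h_1(0)=\rho(\eta)h_j(z)$ for some $\eta$, $j$ and $z$. Apply \eqref{eq:hurwitz} and \eqref{eq:precise} to the points $\rho_k(\eta^{-1}\gamma_k)h_{1,k}(0)$. We obtain $j=1$, $\eta^{-1}\gamma_k\in G_1$ and $\eta^{-1}\gamma_k(0)\to z$. Since $G_1$ acts freely and discontinuously on $\D$, the sequence $\gamma_k$ is eventually constant. Hence $\phi\in\rho(G)$.
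\end{proof}

\section{Degenerate ends of the limit groups}\label{sec:degenerate}

The first lemma is Brock's argument from \cite{Bro01}.

\begin{lemma}\label{lem:unreal}
Suppose that $Q(Y_k,X_k)\to\rho$ in $AH(S)$, that $\mu_k\to\mu$ in $\ML(S)$, and that $\ell_{X_k}(\mu_k)\to0$. Then the closed leaves of $\mu$ are parabolic for $\rho$, and its other components are ending laminations of $\rho$.
\end{lemma}

\begin{proof}
By \eqref{eq:bers} and continuity, $L(\rho,\mu)=0$. Now apply Theorem \ref{thm:length}.
\end{proof}

The next two lemmas are used only for Theorem \ref{thm:general}.

\begin{lemma}\label{lem:twosides}
Let $\mu$ and $\mu'$ be non-zero transverse measures on the same minimal lamination $\lambda$, which is not a closed curve. If $\ell_{X_k}(\mu)\to0$ and $\ell_{Y_k}(\mu')\to0$, then $Q(Y_k,X_k)$ does not converge in $AH(S)$.
\end{lemma}

\begin{proof}
Let $U$ be the subsurface filled by $\lambda$. In a pants decomposition of bounded length on $X_k$, choose a curve $\alpha_k$ that meets $U$ essentially. The collar lemma gives $i(\alpha_k,\mu)\leq C\ell_{X_k}(\mu)$ with $C$ independent of $k$. A curve $c_k$ in the projection of $\alpha_k$ to $U$ then satisfies
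$$
i(c_k,\mu)\leq2\,i(\alpha_k,\mu)\to0.
$$
So every projective accumulation point of $c_k$ has zero intersection number with $\mu$. Since $\lambda$ is minimal and fills $U$, such a point is supported on $\lambda$. Hence $\pi_U(X_k)\to\lambda$, and in the same way $\pi_U(Y_k)\to\lambda$. Theorem \ref{thm:BBCM} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:ends}
In the setting of \S\ref{sec:finite}, the ends of $N_\rho$ correspond bijectively to the pieces $U_j$ and $W_i$. Each end is incompressible, and its surface is homeomorphic to the corresponding piece. Its invariant is $\lambda_j$ or $X_{\infty,i}$, respectively.
\end{lemma}

\begin{proof}
Lemma \ref{lem:embed} gives distinct geometrically finite ends for the $W_i$.

Consider a piece $U_j$, and restrict $\rho_k$ to the fundamental group of the component of $X$ containing it. These restrictions are quasi-Fuchsian. By \eqref{eq:length} and Lemma \ref{lem:unreal}, the corresponding cover of $N_\rho$ has a degenerate end with surface $U_j$ and ending lamination $\lambda_j$. The volume of $N_\rho$ is infinite because $\chi(G)<0$. By Theorem \ref{thm:cover}, this end finitely covers a degenerate end $E_j$ of $N_\rho$, whose ending lamination lifts to $\lambda_j$. The fundamental group of $E_j$ is torsion-free and has a finite-index subgroup that injects into $G$. So $E_j$ is incompressible.

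We claim that these coverings have degree one and that the ends $E_j$ are distinct. Suppose not, and let $G_E<G$ be the fundamental group of an end $E$ at which the claim fails. Then there are two distinct components $\widetilde U$ and $\widetilde U'$ of the preimage of $\bigcup_jU_j$ in $\Omega(G)$ whose stabilizers $J$ and $J'$ have finite index in $G_E$, and whose laminations are both induced by the ending lamination of $E$. If two pieces cover $E$, take a suitable lift of each. If one piece covers $E$ with degree greater than one, take $\widetilde U'=\gamma\widetilde U$ with $\gamma\in G_E\setminus J$.

Let $U$ and $U'$ be the images of $\widetilde U$ and $\widetilde U'$ in $X$. Let $\mu$ and $\mu'$ be the components of $V(q)$ in them, with supports $\lambda$ and $\lambda'$. The finite cover $\widehat F$ of the surface of $E$ with fundamental group $J\cap J'$ has finite covering maps
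$$
p\colon\widehat F\to U,\qquad p'\colon\widehat F\to U',\qquad p^{-1}(\lambda)=p'^{-1}(\lambda').
$$

Two distinct lifts of pieces in one component of $\Omega(G)$ are separated by a lift of a curve of $C_q$, so their stabilizers have cyclic intersection. Since $J\cap J'$ is not cyclic, $\widetilde U$ and $\widetilde U'$ lie in different components $\Delta$ and $\Delta'$ of $\Omega(G)$. Let $\Delta^-$ be the complement of $\overline\Delta$. Then $\Delta'\subset\Delta^-$. The restriction of $\rho_t$ to the stabilizer of $\Delta$ is a quasi-Fuchsian representation $Q(Y_t,X_t^\Delta)$. Here $X_t^\Delta$ is a component of $X_t$, and $\bar Y_t$ is the quotient of $w_t(\Delta^-)$.

By the Schwarz lemma, the inclusion $w_t(\Delta')\subset w_t(\Delta^-)$ does not increase hyperbolic lengths. It commutes with $\rho_t(J\cap J')$, so
$$
\ell_{Y_t}(p(c))\leq\ell_{X_t}(p'(c))
$$
for every closed curve $c$ on $\widehat F$. By continuity, the same inequality holds for measured laminations on $\widehat F$. Apply it to the lift of $\mu'$. The push-forward of this lift by $p$ is a non-zero transverse measure $\mu''$ on $\lambda$, and \eqref{eq:length} gives
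$$
\ell_{Y_t}(\mu'')\leq\deg(p')\,\ell_{X_t}(\mu')\to0,\qquad\ell_{X_t}(\mu)\to0.
$$
The representations $Q(Y_{t_k},X_{t_k}^\Delta)$ converge, which contradicts Lemma \ref{lem:twosides}. This proves the claim.

By \eqref{eq:pieces}, the Euler characteristics of the ends that we have found add up to $2\chi(G)$. Every end has negative Euler characteristic, so \eqref{eq:euler} shows that there are no others.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $\rho\in\overline{B_Z}$ be an accumulation point of $Q(Z,X_t)$. By \eqref{eq:length} and Lemma \ref{lem:unreal}, the closed leaves of $V(q)$ lie in $P(\rho)$. Moreover, each $U_j$ is a component of $S\setminus P(\rho)$ with ending lamination $\lambda_j$. In particular $\rho\in\partial B_Z$.

By Lemma \ref{lem:embed}, each $X_{\infty,i}$ is a component of the conformal boundary other than $\bar Z$, and its fundamental group is $\pi_1(W_i)$. So $W_i$ is a component of $S\setminus P(\rho)$ as well. The equivariance of $h_i$ shows that its invariant is $X_{\infty,i}$ as a marked surface.

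The $U_j$ and $W_i$ are all the components of $S\setminus C_q$. Hence $P(\rho)=C_q$, and the end invariants of $\rho$ are those listed in (i). By Theorem \ref{thm:ELT}, the ray has only one accumulation point. Since $\overline{B_Z}$ is compact, the ray converges.

The conformal boundary of the limit consists of $\bar Z$ and the $X_{\infty,i}$, so the hypothesis of Lemma \ref{lem:strong} holds. Thus every sequence $t_k\to\infty$ has a subsequence along which (ii) holds, and (ii) follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:same}}]
By Theorem \ref{thm:main}(i), the condition says that the two endpoints have the same end invariants. By Theorem \ref{thm:ELT}, this is equivalent to their equality.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:onto}}]
Let $\rho\in\partial B_Z$. Give each curve of $P(\rho)$ weight one, and give each ending lamination a non-zero transverse measure. The sum $\mu$ is non-zero because $\rho$ is not quasi-Fuchsian. Choose $q_0$ with $V(q_0)=\mu$. Each $\alpha\in P(\rho)$ is the core of a vertical cylinder of height one; let $c_\alpha$ be its circumference. Cutting along the middle circles of these cylinders gives one flat part for each component of $S\setminus P(\rho)$.

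Let $W$ be a component whose invariant is a conformal structure $R\in\T(W)$. At least one puncture of $R$ comes from $P(\rho)$. By Strebel's theorem \cite[\S23]{Str}, there is a differential on $R$ with double poles at these punctures and at most simple poles at the others, such that $R$ is the union of its vertical critical graph and half-infinite cylinders of the prescribed circumferences $c_\alpha$. Cut these cylinders at height $1/2$. Using the marking of $R$, glue the result in place of the flat part over $W$.

Do this for every such $W$. The new flat surface defines a differential $q$ with $V(q)=\mu$ and $C_q=P(\rho)$, whose limit surface over each $W$ is the corresponding $R$. Scaling $q$ to norm one changes neither the support of $V(q)$ nor these conformal structures. By Theorems \ref{thm:main} and \ref{thm:ELT}, the ray of $q$ ends at $\rho$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:general}}]
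We first show that the ray has at most countably many accumulation points. There are countably many topological types of compact cores with their cusps. For each type, Lemma \ref{lem:ends} shows that every end invariant is the image of one of the finitely many objects $\lambda_j$ and $X_{\infty,i}$ under a homeomorphism of surfaces. There are countably many isotopy classes of such homeomorphisms. By Theorem \ref{thm:ELT}, the manifolds $N_\rho$ therefore fall into countably many isometry classes. For each of them there are countably many isomorphisms from $G$ to its fundamental group. This proves the assertion.

Suppose that the ray does not eventually leave every compact set, so that it has an accumulation point $\rho$. Choose a metric on $AH(G)$; small closed balls about $\rho$ are compact. If the continuous path $\rho_t$ does not converge to $\rho$, then for every sufficiently small $\varepsilon>0$ it meets the sphere of radius $\varepsilon$ about $\rho$ at arbitrarily large times. Each of these spheres then contains an accumulation point, which contradicts countability.
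\end{proof}

\begin{xrem}
Let $G$ be a Schottky group of rank at least two. Take two meridians $\alpha$ and $\beta$ that fill the boundary of the handlebody. The product of Dehn twists $T_\alpha T_\beta^{-1}$ is pseudo-Anosov and acts trivially on $G$. Its Teichm\"uller axis therefore projects to a non-constant periodic path in $AH(G)$. So Theorem \ref{thm:general} fails for compressible boundary.
\end{xrem}

\section{Boundary values of Teichm\"uller disks}

Let $\mathcal Q$ be the bundle of non-zero integrable holomorphic quadratic differentials over $\T(S)$. The Masur--Veech measure $\nu$ on $\mathcal Q$ is invariant under the rotations $q\mapsto e^{i\theta}q$. Up to a constant, it is the pull-back of the product of two Thurston measures by the embedding $q\mapsto(V(q),H(q))$ \cite{Mir}. The next lemma rests on the same codimension count as Gabai's construction of almost filling paths \cite{Gab}.

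\begin{lemma}\label{lem:generic}
For $\nu$-almost every $q$, the differential $e^{i\theta}q$ is rigid for all $\theta$.
\end{lemma}

\begin{proof}
Suppose that $q$ is not rigid. Then some $W_i$ contains a non-peripheral curve $\alpha$ and has a boundary curve $\delta\in C_q$. These curves are disjoint and not isotopic, and
\begin{equation}\label{eq:two}
i(V(q),\alpha)=i(V(q),\delta)=0.
\end{equation}
There are countably many pairs $(\alpha,\delta)$. Fix one, and let $\mathcal E$ be the closed set of differentials having a rotation that satisfies \eqref{eq:two}. It suffices to prove that $\nu(\mathcal E\cap\mathcal K)=0$ for every compact rotation-invariant set $\mathcal K\subset\mathcal Q$.

The flat geodesic representative of a curve $c$ realizes its intersection numbers with both $V(q)$ and $H(q)$. Integrating $|\mathrm{Re}(e^{i\theta/2}dz)|\leq|dx|+|\theta||dy|$ along it gives
$$
i(V(e^{i\theta}q),c)\leq i(V(q),c)+|\theta|\,i(H(q),c).
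$$
Let $A$ be the maximum of $i(H(q),\alpha)+i(H(q),\delta)$ on $\mathcal K$, and put
$$
\mathcal E_\varepsilon=\{q\in\mathcal K\mid i(V(q),\alpha)+i(V(q),\delta)\leq A\varepsilon\}.
$$
For small $\varepsilon$, each rotation orbit in $\mathcal E\cap\mathcal K$ meets $\mathcal E_\varepsilon$ in a set containing an arc of angle $2\varepsilon$. By Fubini's theorem,
$$
\frac{\varepsilon}{\pi}\,\nu(\mathcal E\cap\mathcal K)\leq\nu(\mathcal E_\varepsilon).
$$
Take Dehn--Thurston coordinates for a pants decomposition containing $\alpha$ and $\delta$. The Thurston measure is a multiple of Lebesgue measure, and $i(\cdot,\alpha)$ and $i(\cdot,\delta)$ are two of the coordinates. Hence $\nu(\mathcal E_\varepsilon)=O(\varepsilon^2)$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:disk}}]
Write $V_\theta=V(e^{-i\theta}q)$, which depends continuously on $\theta$.

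(i) In the Bers embedding, $\Phi$ is a bounded holomorphic map. By Theorem \ref{thm:main} it has a limit along every radius, and by Lindel\"of's theorem these limits are non-tangential. Suppose that the limits at $e^{i\theta}$ and $e^{i\theta'}$ are the same group $\rho$. Then $V_\theta$ and $V_{\theta'}$ are both supported on the lamination formed by $P(\rho)$ and the ending laminations of $\rho$. Hence
$$
0=i(V_\theta,V_{\theta'})=\Bigl|\sin\frac{\theta-\theta'}{2}\Bigr|,
$$
and so $e^{i\theta}=e^{i\theta'}$.

(ii) Let $z_k=(\tanh t_k)e^{i\theta_k}$ tend to $e^{i\theta}$, and suppose that $\Phi(z_k)\to\rho$. Then $V_{\theta_k}\to V_\theta$, and \eqref{eq:length} shows that the length of $V_{\theta_k}$ on $\tau_q(z_k)$ tends to zero. By Lemma \ref{lem:unreal}, the closed leaves of $V_\theta$ lie in $P(\rho)$, and its other components are ending laminations of $\rho$. If $e^{-i\theta}q$ is rigid, all remaining pieces are pairs of pants. They contain no further curves and have no moduli, so $\rho$ has the same end invariants as the radial limit. By Theorem \ref{thm:ELT} and the compactness of $\overline{B_Z}$, the unrestricted limit exists.

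By Lemma \ref{lem:pieces}, a non-rigid differential has a vertical saddle connection. Since $q$ has only countably many saddle connections, there are only countably many non-rigid directions.

(iii) By Lemma \ref{lem:generic} and (ii), for almost every $q$ the map $\Phi$ has an unrestricted limit at every point of $\partial\D$. It therefore extends continuously to $\overline\D$. The extension maps $\D$ injectively into $B_Z$, and by (i) it maps $\partial\D$ injectively into $\partial B_Z$. Since $\overline\D$ is compact, it is an embedding.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abi} W. Abikoff, \emph{Degenerating families of Riemann surfaces}, Ann. of Math. 105 (1977), 29--44.

\bibitem{Ago} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem{Ber} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970), 570--600.

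\bibitem{Bon} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986), 71--158.

\bibitem{Bro00} J. Brock, \emph{Continuity of Thurston's length function}, Geom. Funct. Anal. 10 (2000), 741--797.

\bibitem{Bro01} J. Brock, \emph{Boundaries of Teichm\"uller spaces and end-invariants for hyperbolic 3-manifolds}, Duke Math. J. 106 (2001), 527--552.

\bibitem{BBCM} J. Brock, K. Bromberg, R. Canary and Y. Minsky, \emph{Convergence properties of end invariants}, Geom. Topol. 17 (2013), 2877--2922.

\bibitem{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: the ending lamination conjecture}, Ann. of Math. 176 (2012), 1--149.

\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006), 385--446.

\bibitem{Can93} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993), 1--35.

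\bibitem{Can96} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996), 751--778.

\bibitem{Gab} D. Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. 13 (2009), 1017--1041.

\bibitem{Gup} S. Gupta, \emph{Limits of harmonic maps and crowned hyperbolic surfaces}, Trans. Amer. Math. Soc. 372 (2019), 7573--7596.

\bibitem{HS} F. Herrlich and G. Schmith\"usen, \emph{On the boundary of Teichm\"uller disks in Teichm\"uller and in Schottky space}, in Handbook of Teichm\"uller theory, Vol. I, Eur. Math. Soc., 2007.

\bibitem{HLMQ} G. Hu, Z. Lyu, H. Miyachi and Y. Qi, \emph{The asymptoticity of pairs of Teichm\"uller rays}, arXiv:2511.00863.

\bibitem{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979), 221--274.

\bibitem{JM} T. J\o rgensen and A. Marden, \emph{Algebraic and geometric convergence of Kleinian groups}, Math. Scand. 66 (1990), 47--72.

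\bibitem{KT} S. Kerckhoff and W. Thurston, \emph{Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. 100 (1990), 25--47.

\bibitem{Kla} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022), 705--723.

\bibitem{Len} A. Lenzhen, \emph{Teichm\"uller geodesics that do not have a limit in $\mathcal{PMF}$}, Geom. Topol. 12 (2008), 177--197.

\bibitem{Lev} G. Levitt, \emph{Foliations and laminations on hyperbolic surfaces}, Topology 22 (1983), 119--135.

\bibitem{Mas75} H. Masur, \emph{On a class of geodesics in Teichm\"uller space}, Ann. of Math. 102 (1975), 205--221.

\bibitem{Min99} Y. Minsky, \emph{The classification of punctured-torus groups}, Ann. of Math. 149 (1999), 559--626.

\bibitem{Min10} Y. Minsky, \emph{The classification of Kleinian surface groups, I: models and bounds}, Ann. of Math. 171 (2010), 1--107.

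\bibitem{Mir} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008), Art. ID rnm116.

\bibitem{Miy} H. Miyachi, \emph{Pluripotential theory on Teichm\"uller space II: Poisson integral formula}, arXiv:1810.04343.

\bibitem{Ohs} K. Ohshika, \emph{Reduced Bers boundaries of Teichm\"uller spaces}, Ann. Inst. Fourier 64 (2014), 145--176.

\bibitem{Str} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{Thu0} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Thu1} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, I: deformation of acylindrical manifolds}, Ann. of Math. 124 (1986), 203--246.

\bibitem{Thu2} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II: surface groups and 3-manifolds which fiber over the circle}, arXiv:math/9801045.

\bibitem{Wal} C. Walsh, \emph{The asymptotic geometry of the Teichm\"uller metric}, Geom. Dedicata 200 (2019), 115--152.

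\end{thebibliography}

\end{document}
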